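\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\lan}[1]{\left\langle #1\right\rangle}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\Zo}{\mathring Z}
\newcommand{\kM}{k_{\max}}
\newcommand{\km}{k_{\min}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Sym}{\operatorname{Sym}}
\renewcommand{\Re}{\operatorname{Re}}

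\numberwithin{equation}{section}
\title[White noise for stochastic KdV-Burgers]{Invariance of white noise for stochastic KdV-Burgers with fractional dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the dynamics of the stochastic KdV-Burgers equation forced by the derivative of space-time white noise, and of its analogues with dissipation of any order $\be\in(0,2]$. On the circle, the Galerkin approximations converge in probability to a global Markov process which preserves white noise and is exponentially mixing. For dispersion of order $1+\al\in[2,3]$, on the circle or the line, we obtain stationary solutions when $\al+\be>2$ and uniqueness in law when $\al+3\be>5$. These ranges reach below $\be=\frac32$, where the equation is supercritical for the parabolic scaling. The main tool is a version on Wiener chaos of the dissipation-normalized Bourgain space of Flores, Oh and Smith.
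\end{abstract}
\maketitle

\section{Introduction}

We consider the stochastic dispersive Burgers equations
\begin{equation}\label{eq:main}
\p_t u + D^\al\p_x u + D^\be u = \p_x(u^2) + \sqrt2\, D^{\be/2}\xi, \qquad t>0,\quad x\in\T \text{ or } \R,
\end{equation}
where $D=|\p_x|$, $\al\in[1,2]$, $\be\in(0,2]$, and $\xi$ is space-time white noise. The dispersion is that of Korteweg-de Vries (KdV) for $\al=2$ and that of Benjamin-Ono for $\al=1$. The forcing balances the dissipation, so that spatial white noise is formally invariant. For $\al=\be=2$ this is the stochastic KdV-Burgers equation, that is, the equation for the slope of a Kardar-Parisi-Zhang interface with an Airy term added.

White noise lies in $H^s_{\rm loc}$ only for $s<-\frac12$, so $u^2$ has no classical meaning. The difficulty grows as $\be$ decreases. The parabolic rescaling $u\mapsto \ve^{1/2}u(\ve^\be t,\ve x)$ multiplies the nonlinearity by $\ve^{\be-3/2}$, and hence the equation is supercritical for this scaling when $\be<\frac32$. For $\be\le1$ and without dispersion, even the time average of the Wick square of the linear solution has infinite variance.

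The equation without dispersion has been studied at length. For $\be=2$ it was solved through the Cole-Hopf transform by Bertini and Giacomin \cite{BG}, and pathwise by Hairer \cite{H} on the circle. Gon\c calves and Jara \cite{GoJ} introduced energy solutions, whose uniqueness is due to Gubinelli and Perkowski \cite{GP1}. On the circle, Gubinelli and Jara \cite{GJ} constructed such solutions for $\be>1$ and proved pathwise uniqueness for $\be>\frac52$. Uniqueness in law was proved for $\be>\frac32$ in \cite{GP2}, and that approach has since been extended to scaling-critical equations \cite{GPP}. For the critical and supercritical Burgers equations in higher dimensions, Cannizzaro, Gubinelli and Toninelli \cite{CGT} obtained Gaussian limits after sending the coupling constant to zero.

For deterministic KdV, white noise is invariant on the circle by the work of Quastel and Valk\'o \cite{QV} and Oh \cite{O}, and on the line by the work of Killip, Murphy and Visan \cite{KMV}. Oh, Quastel and Sosoe \cite{OQS} treated periodic KdV with additive space-time white noise. Exponential mixing for damped KdV is known for much more regular forces; see for instance \cite{CXZZ}.

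Two works are closest to ours. Richards \cite{R} raised the problem of constructing the flow of \eqref{eq:main} for $\al=\be=2$ and proving that it preserves white noise. He obtained local well-posedness with white noise data after smoothing the force by a fractional derivative, and global well-posedness after further smoothing. The smoothing destroys the invariance. Gubinelli and Perkowski \cite{GP2} proved uniqueness by solving the resolvent equation of the generator on Wiener chaos. Their estimates compare the nonlinearity with the dissipation alone, which is the reason for the restriction on $\be$.

Our starting point is an idea of Flores, Oh and Smith \cite{FOS}, developed for the stabilization of a deterministic equation. They measure the distance to the dispersion curve in units of the damping rate, through the weight
\[
\lan{k}^{\be/2}\lan{\frac{\tau-k|k|^\al}{\lan{k}^\be}}^b,
\]
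and they recover the derivative in the nonlinearity when $\al+\be>2$. At $b=\frac12$ this is the weight of Molinet and Ribaud \cite{MR}. We place the same weight on the kernels of a Wiener chaos expansion, with the damping rate and the frequency replaced by sums over all variables of the kernel. The resulting norms act on functions of the solution, and they give bounds which are global in time.

Let $\T_\ell=\R/2\pi\ell\mathbb Z$ for $1\le \ell<\infty$, and put $\T=\T_1$ and $\T_\infty=\R$. Let $\nu_\ell$ be the law of white noise on $\T_\ell$, with the mean removed if $\ell<\infty$. Fix an even, compactly supported function $\rho:\R\to[0,1]$ which is continuous at $0$ with $\rho(0)=1$, and put $\Pi_N=\rho(D/N)$. For $\ell<\infty$, let $u^N$ be the mean-zero solution of
\begin{equation}\label{eq:N}
\p_t u^N + D^\al\p_x u^N + D^\be u^N = \Pi_N\p_x(\Pi_Nu^N)^2 + \sqrt2\, D^{\be/2}\xi
\end{equation}
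with initial value $u_0$ of law $\nu_\ell$, independent of $\xi$. The space of distributions $\cE$ and the notion of energy solution are defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{th:law}
Let $\al\in[1,2]$ and $2-\al<\be\le2$. Let $N_j\to\infty$, and let either $\ell_j=\ell=1$ or $\ell_j\to\ell=\infty$.
\begin{enumerate}
\item[(a)] The laws of the solutions $u^{N_j}$ on $\T_{\ell_j}$ are tight in $C([0,\infty);\cE)$. Every limit point is a stationary, non-Gaussian energy solution of \eqref{eq:main} on $\T_\ell$, with law $\nu_\ell$ at each time.
\item[(b)] Suppose also that $\al+3\be>5$. For each initial law with bounded density with respect to $\nu_\ell$ there is an energy solution, it is unique in law, and it is a Markov process. In particular $u^{N_j}$ converges in law, and the limit does not depend on $\rho$.
\end{enumerate}
\end{theorem}

\textit{Remark:} Part (b) covers $\be>1$ for KdV and $\be>\frac43$ for Benjamin-Ono. For $\be>\frac32$ one can expect the estimates of \cite{GP2} to suffice. The main content lies in the range $\be<\frac32$, where to our knowledge no uniqueness result was available.

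For KdV on the circle we obtain strong solutions, for every positive order of dissipation.

\begin{theorem}\label{th:strong}
Let $\al=2$, $0<\be\le2$, $\ell=1$ and $\rho=1_{[-1,1]}$. For all $T>0$ and $s<-\frac12$, the solutions $u^N$ with a common $(u_0,\xi)$ converge in probability in $C([0,T];H^s(\T))$. The limit $u$ is adapted and solves \eqref{eq:main} in the sense of distributions, with $\p_x(u^2)=\lim_{M\to\infty}\p_x(\Pi_Mu)^2$. It is a Markov process which preserves $\nu_1$, and its semigroup satisfies
\[
\Big\|P_tF-\int F\,d\nu_1\Big\|_{L^2(\nu_1)}\le e^{-t}\|F\|_{L^2(\nu_1)}.
\]
\end{theorem}

\textit{Remark:} The case $\be=2$ solves the problem of \cite{R}, since $D\xi$ and $\p_x\xi$ have the same law. We do not prove convergence in probability on the line or for $\al<2$. In those cases uniqueness remains open when $\al+3\be\le5$.

The paper is arranged as follows. Section~\ref{sec:prelim} introduces the spaces and the generator, and Section~\ref{sec:bil} contains the bilinear estimate. In Section~\ref{sec:bourgain} we deduce bounds for time averages and for the resolvent, which give Theorem~\ref{th:law} in Section~\ref{sec:th1}. Section~\ref{sec:stab} treats the linear equation satisfied by the difference of two solutions, and Section~\ref{sec:th2} proves Theorem~\ref{th:strong}. Two elementary integrals are estimated in Appendix~\ref{app}.

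\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
We assume throughout that $\al\in[1,2]$ and $2-\al<\be\le2$. Constants in $\lesssim$ may depend on $\al$, $\be$, the time horizon and fixed exponents. They do not depend on $N$ or $\ell$, nor on the parameters $\la$ and $\tau$ below unless this is said. We write $\lan{x}=(1+x^2)^{1/2}$ and $L_k=k|k|^\al$.

The symbol $\int dk$ means $(2\pi\ell)^{-1}\sum_{k\in\ell^{-1}\mathbb Z\setminus\{0\}}$ if $\ell<\infty$, and Lebesgue measure divided by $2\pi$ if $\ell=\infty$. Thus $u(x)=\int\hat u(k)e^{ikx}dk$. For a Schwartz function $f$ put $u[f]=\int f\hat u\,dk$. If periodic distributions are regarded as distributions on $\R$, this pairing does not depend on $\ell$. Let $\cE$ be the Hilbert space with norm $\big(\sum_j(1+j)^{-J_0}|u[h_j]|^2\big)^{1/2}$, where $h_j$ are the Hermite functions and $J_0$ is a large fixed number.

Each $F\in L^2(\nu_\ell)$ has a Wiener chaos expansion with symmetric kernels,
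\[
F=\sum_{n\ge0}\int F_n(k_1,\dots,k_n):\!\hat u(k_1)\cdots\hat u(k_n)\!:dk,\qquad \|F\|^2=\sum_{n\ge0}n!\int|F_n|^2dk .
\]
Any function of $n$ and of
\[
S=\sum_{j=1}^n|k_j|^\be,\qquad \Om=\sum_{j=1}^nL_{k_j}
\]
acts on $F$ by multiplying its kernels. Let $\cP$ be the set of finite expansions whose kernels are restrictions of functions in $C_c^\infty(\R^n)$. Its elements are continuous polynomials on $\cE$.

\subsection{Functional space}
Let $\la\ge1$, $\tau\in\R$, $\kappa\in\{1,2\}$, and $\La=\la+n^\kappa S$. For $b\ne0$ and $q\in\R$ consider the norm
\begin{equation}\label{eq:Z}
\Big\|(n+1)^q\,\La^{\sgn(b)/2}\lan{\frac{\tau+\Om}{\La}}^bF\Big\|.
\end{equation}
The completion of $\cP$ is denoted $Z^b_q$ if $\kappa=2$, and $\Zo^b_q$ if $\kappa=1$. Changing the signs of $b$ and $q$ gives the dual space. For $n=1$ and $|b|\ge\frac12$, this is the weight of \cite{FOS}. The factor $n^\kappa$ will pay for the growth of the nonlinearity with the degree of the chaos.

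We also use the space $Y_q$ with norm
\[
\|F\|_{Y_q}=\|(n+1)^q(1+S+|\Om|)^{-1/2}F\|.
\]
For $\tau=0$ we have $Y_q\subset Z^{-1/2}_q$, and both $Z^{-1/2}_{q+1}$ and $\Zo^{-1/2}_{q+1}$ embed in $Y_q$ with constants depending on $\la$.

\subsection{Equation set-up}
Equation \eqref{eq:N} consists of a finite system of stochastic differential equations and of independent Ornstein-Uhlenbeck modes. Its dispersive and nonlinear drifts are divergence free and tangent to the spheres of $L^2$. Hence $u^N$ is global and stationary. On $\cP$ its generator is
\[
\cL^N=-S-i\Om+A^N,\qquad A^N=A^N_++A^N_-,
\]
where, with $\rho_N(l,m)=\rho(l/N)\rho(m/N)\rho((l+m)/N)$,
\begin{align*}
(A_+^NF)_{n+1}&=n\Sym\big[i(k_1+k_2)\rho_N(k_1,k_2)F_n(k_1+k_2,k_3,\dots,k_{n+1})\big],\\
(A_-^NF)_{n-1}&=n(n-1)\Sym\Big[ik_1\int\rho_N(l,k_1-l)F_n(l,k_1-l,k_2,\dots,k_{n-1})\,dl\Big].
\end{align*}
This is the product formula for Wick polynomials, as in \cite{GP2}. The term with two contractions vanishes on symmetrization, since its three frequencies add up to zero. Note that $A_-^N=-(A_+^N)^*$. We write $\cL$, $A$, $A_\pm$ for the operators with $\rho_N=1$, and we allow $\ell=\infty$ for them.

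For $\phi\in\cP$, the process $M^\phi_t=\phi(u^N_t)-\phi(u^N_0)-\int_0^t\cL^N\phi(u^N_{t'})dt'$ is a martingale. For bounded deterministic $g$ of compact support,
\begin{equation}\label{eq:ito}
\E\Big|\int g\,dM^\phi\Big|^2+\E\Big|\int g(t)\,S\phi(u^N_t)\,dt\Big|^2\lesssim\|S^{1/2}\phi\|^2\int|g|^2dt .
\end{equation}
The first bound is It\^o's isometry. The second is the forward-backward argument used in \cite{GJ}. Namely, the time-reversed process has generator $-S+i\Om-A^N$, so $2\int S\phi(u^N_t)dt$ is the sum of a forward and a backward martingale increment.

The following definition adapts the martingale problem of \cite{GP2}.

\begin{definition}\label{def}
A process $u$ with paths in $C([0,\infty);\cE)$ is an \emph{energy solution} of \eqref{eq:main} on $\T_\ell$ if there are $C$ and $q\ge0$ with the following properties.
\begin{enumerate}
\item[(i)] For each $t$, the law of $u_t$ is at most $C\nu_\ell$.
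\item[(ii)] $\E\big|\int_s^tF(u_{t'})dt'\big|^2\le C\|F\|_{Y_q}^2$ for $F\in\cP$ and $0\le t-s\le1$.
\item[(iii)] For $F\in\cP$, the process $F(u_t)-F(u_0)-\int_0^t\cL F(u_{t'})dt'$ is a martingale.
\end{enumerate}
\end{definition}

By (ii), the time integral extends continuously to $F\in Y_q$. This gives a meaning to (iii), since $\cL\cP\subset Y_q$ by Proposition~\ref{pro:bil} below.

\section{Bilinear estimate}\label{sec:bil}

The operator $A_+$ splits a frequency $k$ into $l$ and $k-l$. Let $\kM$ and $\km$ be the largest and the smallest of $|k|$, $|l|$, $|k-l|$. These three numbers have the form $x+y$, $x$, $y$ with $x\ge y$. Since $(x+y)^{1+\al}-x^{1+\al}-y^{1+\al}\ge\al x^\al y$, the resonance function $R=L_l+L_{k-l}-L_k$ obeys the familiar bound
\begin{equation}\label{eq:res}
|R|\gtrsim\kM^\al\km .
\end{equation}

\begin{proposition}\label{pro:bil}
There are $b_0\in(0,\frac12)$ and $\theta\in(0,\frac12)$ such that, for all $q\in\R$ and $N\le\infty$,
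\begin{equation}\label{eq:bil2}
\|A_\pm^NF\|_{Z^{-b_0}_q}\lesssim\la^{-\theta}\|F\|_{Z^{b_0}_q}.
\end{equation}
For $A_+^N$, the factor $\La^{1/2}$ in the norm on the right may be replaced by $nS^{1/2}$. If $\al+3\be>5$, then also
\begin{equation}\label{eq:bil1}
\|A_\pm^NF\|_{\Zo^{-1/2}_q}\lesssim\la^{-\theta}\|F\|_{\Zo^{1/2}_q}.
\end{equation}
\end{proposition}

\begin{proof}
By duality it suffices to treat $A_+^N$. Since it raises the degree by one, we may take $q=0$ and $F$ of a single degree $n\ge1$. Let $(\kappa,b)$ be $(2,b_0)$ or $(1,\frac12)$. Primes will denote the values of $S$, $\Om$, $\La$ at the $n+1$ output frequencies. The squared output weight is
\[
\omega=\La'^{-1}\lan{(\tau+\Om')/\La'}^{-2b}.
\]

We have $(A_+^NF)_{n+1}=\frac2{n+1}\sum_{i<j}X_{ij}$, where $|X_{ij}|\le|k_i+k_j|\,|F_n(k_i+k_j,\dots)|$. The numbers
\[
g_{ij}=\frac1{n^2}+\frac{|k_i|^\be+|k_j|^\be}{nS'}
\]
satisfy $\sum_{i<j}g_{ij}\le2$. We apply the Cauchy-Schwarz inequality with these weights, in the spirit of the graded sector estimates of \cite{SVY,CGT}, and then use the symmetry of $F_n$. This gives
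\begin{equation}\label{eq:CS}
(n+1)!\int\omega\,|(A_+^NF)_{n+1}|^2\lesssim n!\int|F_n|^2\sum_{j=1}^nk_j^2\int\min\Big(n^2,\frac{nS'}{\kM^\be}\Big)\,\omega\,dl\,dk .
\end{equation}
In the $j$th term, the output frequencies are obtained by splitting $k_j$ into $l$ and $k_j-l$.

Since $|l|^\be+|k_j-l|^\be\ge\kM^\be/4$, we have $S'\ge(S+\kM^\be)/8$, and so $\La'\gtrsim\La+\kM^\be$. Also $\Om'=\Om+R$. Because the modulation is divided by the damping rate, Peetre's inequality gives
\[
\lan{\frac{\tau+\Om'}{\La'}}^{-1}\lesssim\lan{\frac R{\La'}}^{-1}\lan{\frac{\tau+\Om}{\La}}.
\]
Hence, by \eqref{eq:res},
\[
\omega\lesssim\La'^{2b-1}(\La'+\kM^\al\km)^{-2b}\lan{(\tau+\Om)/\La}^{2b}.
\]

For $\kappa=2$, take $2b_0=1-\ve_0$ with $\ve_0$ from Lemma~\ref{le:int}(a), and bound the minimum in \eqref{eq:CS} by $n^2$. For $\kappa=1$, use $nS'\le\La'$ and Lemma~\ref{le:int}(b). In both cases the sum over $j$ in \eqref{eq:CS} is at most a constant times
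\[
\la^{-2\theta}\,n^\kappa S\lan{(\tau+\Om)/\La}^{2b}.
\]
As $n^\kappa S\le\La$, this proves all the assertions.
\end{proof}

\section{Bourgain space estimates}\label{sec:bourgain}

We first improve \eqref{eq:ito} by taking the dispersion into account.

\begin{proposition}\label{pro:avg}
There is $\la_*\ge1$ with the following property. Let $\la\ge\la_*$, $\tau\in\R$, and let $\chi:[s,t]\to[0,1]$ be monotone and $C^1$. Then, for $F\in\cP$,
\[
\E\Big|\int_s^t\chi(t')e^{-i\tau t'}F(u^N_{t'})\,dt'\Big|^2\lesssim\frac1\la\Big(1+\la\int_s^t\chi\Big)^2\|F\|^2_{Z_1^{b_0-1}}.
\]
\end{proposition}

\textit{Remark:} The exponent $b_0-1$ is strictly below $-\frac12$, and no power of $\La$ is lost for it. This benefit of the normalization is needed in Section~\ref{sec:th2}.

\begin{proof}
The multiplier $G=(\La+i(\tau+\Om))^{-1}$ is an isometry from $Z_1^{b_0-1}$ to $Z_1^{b_0}$, and $Z_1^{-b_0}\subset Z_1^{b_0-1}$. By \eqref{eq:bil2}, the operator $A^NG$ has norm at most $\frac12$ on $Z_1^{b_0-1}$ when $\la\ge\la_*$. Put
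\[
\phi=G\sum_{j<m}(A^NG)^jF,\qquad F^{(m)}=(A^NG)^mF .
\]
Then $\phi\in\cP$, $\|\phi\|_{Z_1^{b_0}}\le2\|F\|_{Z_1^{b_0-1}}$, and
\[
F=(\la+i\tau-\cL^N)\phi+(n^2-1)S\phi+F^{(m)}.
\]

The polynomials $F^{(m)}$ involve a fixed finite set of modes and have degree $O(m)$. On them the weight \eqref{eq:Z} is bounded below by an inverse power of $m$, so $\|F^{(m)}\|\to0$. The contribution of the last term therefore vanishes as $m\to\infty$.

For the second term we use \eqref{eq:ito} and $\|n^2S^{1/2}\phi\|\le\|\phi\|_{Z_1^{b_0}}$. By It\^o's formula, the contribution of the first term is
\[
\int_s^t(\la\chi+\chi')e^{-i\tau t'}\phi(u^N_{t'})dt'-\Big[\chi e^{-i\tau t'}\phi(u^N_{t'})\Big]_s^t+\int_s^t\chi e^{-i\tau t'}dM^\phi .
\]
It is bounded by means of stationarity, \eqref{eq:ito}, $\int|\chi'|\le1$, and $\la\|\phi\|^2\le\|\phi\|^2_{Z_1^{b_0}}$.
\end{proof}

With the smaller weight $\kappa=1$ we can solve the resolvent equation itself.

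\begin{proposition}\label{pro:res}
Let $\al+3\be>5$, $\tau=0$ and $q\ge0$. For all sufficiently large $\la$ and all $f\in\cP$, there is $\phi\in\Zo_q^{1/2}$ with $(\la-\cL)\phi=f$.
\end{proposition}

\begin{proof}
Let $E_m$ be the projection onto kernels with $n\le m$ and all $|k_j|\le m$, where $m$ is so large that $E_mf=f$. On its range, $E_m\cL$ is bounded by \eqref{eq:bil1} and dissipative. Hence there is $\phi=E_m\phi$ with $(\la-E_m\cL)\phi=f$. We pair this equation with
\[
\psi=(n+1)^{2q}(n+1+i\sgn\Om)\phi
\]
and take real parts. The linear part gives
\[
\Re\lan{(\la+S+i\Om)\phi,\psi}=\big\|(n+1)^q\big((n+1)(\la+S)+|\Om|\big)^{1/2}\phi\big\|^2\ge\|\phi\|^2_{\Zo_q^{1/2}}.
\]

The identity $A_-=-A_+^*$ removes one power of $n$ from the nonlinear part:
\[
\Re\lan{A\phi,(n+1)^{2q+1}\phi}=\Re\lan{A_+\phi,\big((n+1)^{2q+1}-n^{2q+1}\big)\phi}.
\]
Thus \eqref{eq:bil1} yields $|\Re\lan{A\phi,\psi}|\lesssim\la^{-\theta}\|\phi\|^2_{\Zo_q^{1/2}}$. For large $\la$ we conclude that $\|\phi\|_{\Zo_q^{1/2}}\lesssim\|f\|_{\Zo_{q+1}^{-1/2}}$, uniformly in $m$. Since $\cL:\Zo_q^{1/2}\to\Zo_q^{-1/2}$ is bounded, any weak limit as $m\to\infty$ is a solution.
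\end{proof}

\section{Proof of Theorem~\ref{th:law}}\label{sec:th1}

We begin with tightness. Let $F=u[f]$, with $f$ of compact support. Use Proposition~\ref{pro:avg} with $\chi=1$, $\tau=0$, $\la=\la_*/(t-s)$, and then the refined bound for $A_+^N$ in Proposition~\ref{pro:bil}. For $0<t-s\le1$ we get
\[
\E\Big|\int_s^tA^NF(u^N_{t'})dt'\Big|^2\lesssim(t-s)^{1+2\theta}\int\lan{k}^5|f|^2dk .
\]
This extends to Schwartz $f$ by continuity. The other terms in the equation for $u^N[f]$ are a Brownian motion and a linear drift. Kolmogorov's criterion gives
\begin{equation}\label{eq:holder}
\E\big\|u^N[f]\big\|^2_{C^{\theta/2}([0,T])}\lesssim\sup_k\lan{k}^8|f(k)|^2 .
\end{equation}
For $f=h_j$ the right side grows polynomially in $j$. Hence the laws are tight if $J_0$ is large.

Let $u$ be a limit point. It is stationary with marginal $\nu_\ell$. If kernels in $C_c^\infty$ are fixed, the corresponding Wick polynomials for $\nu_{\ell_j}$ converge locally uniformly on $\cE$ to the one for $\nu_\ell$, because the contractions are Riemann sums. Their $Y_1$ norms converge as well, and all their moments are bounded. Proposition~\ref{pro:avg} with $\la=\la_*$ therefore gives (ii) with $q=1$. To obtain (iii) we need the following.

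\begin{claim}\label{cl:app}
Let $F\in\cP$ and $\ve>0$. There is $H\in\cP$ such that $\|\cL F-H\|_{Y_1}\le\ve$ on $\T_\ell$, and $\|\cL^{N_j}F-H\|_{Y_1}\le\ve$ on $\T_{\ell_j}$ for all large $j$.
\end{claim}

\begin{proof}
On the support of the kernels of $F$, the frequencies and $\Om$ are bounded, so $1+|\Om'|\gtrsim_F|R|$. Consider the part of $A_+^NF$ in which one of the two new frequencies exceeds a large number $M$. By \eqref{eq:res}, its squared $Y_1$ norm is at most a constant times
\begin{equation}\label{eq:tail}
\sup_{|k|\le C_F}\int_{|l|>M/2}\frac{k^2\,dl}{|l|^\be+|k||l|^\al}\lesssim_FM^{1-\max(\al,\be)},
\end{equation}
uniformly in $N\le\infty$ and $\ell$. This tends to zero, since $\max(\al,\be)>1$. Remove that part by a continuous cut-off. The remaining kernels of $\cL^{N_j}F$ have a fixed compact support and converge uniformly to continuous functions, which we approximate by smooth ones.
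\end{proof}

Let $X$ be a bounded continuous function of the path up to time $s$. In the identity
\[
\E\Big[X\Big(F(u^{N_j}_t)-F(u^{N_j}_s)-\int_s^t\cL^{N_j}F(u^{N_j}_{t'})dt'\Big)\Big]=0
\]
we may replace $\cL^{N_j}F$ by $H$, at the cost of an error $O(\ve)$. Letting $j\to\infty$ and then $\ve\to0$ proves (iii). For $F=u[f]$, the same approximation shows that the martingale in (iii) is the limit in law of the Brownian forcing terms. Thus $u$ solves \eqref{eq:main} weakly.

Suppose that $u$ were Gaussian. Choose $F\in\cP$ of degree two with $H=A_-F\ne0$, and note that $H\in\cP$ has degree one. Multiply the martingale in (iii) by $\overline{H(u_0)}$ and take expectations. All terms except the one containing $A_-F$ lie in the second or third chaos of the process $u$. Hence
\[
\int_0^t\E\big[\overline{H(u_0)}H(u_{t'})\big]dt'=0 .
\]
Dividing by $t$ and letting $t\to0$ gives $H=0$, a contradiction. This proves (a).

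Now assume $\al+3\be>5$. Weighting the law of a stationary solution by a bounded density evaluated at $u_0$ gives existence in (b). For uniqueness we argue by duality, as in \cite{GP2}. Take two energy solutions with the same initial law, and choose $q$ so that (ii) holds for both. Let $u$ be either of them.

Given $f\in\cP$ and large $\la$, Proposition~\ref{pro:res} provides $\phi\in\Zo_{q+1}^{1/2}$ with $\cL\phi=\la\phi-f$. Approximate $\phi$ in that space by elements of $\cP$. They converge in $L^2(\nu_\ell)$, and their images under $\cL$ converge in $Y_q$. By (i) and (ii), the process
\[
\phi(u_t)-\int_0^t(\la\phi-f)(u_{t'})dt'
\]
is a martingale. The integral here is an ordinary one, because $\la\phi-f$ can be approximated by elements of $\cP$ in $L^2$ and in $Y_q$ simultaneously.

Let $X$ be bounded and measurable with respect to the path up to time $s$. The bounded function $y(t)=\E[X\phi(u_{s+t})]$ satisfies $y'=\la y-\E[Xf(u_{s+t})]$, and so
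\[
\int_0^\infty e^{-\la t}\,\E[Xf(u_{s+t})]\,dt=\E[X\phi(u_s)].
\]
By uniqueness of the Laplace transform, the continuous function $t\mapsto\E[Xf(u_{s+t})]$ is determined by the joint law of $(X,u_s)$. It does not change if $X$ is replaced by $\E[X\,|\,u_s]$. By (i), both statements extend to all $f\in L^2(\nu_\ell)$. The first determines the finite-dimensional distributions by induction, and the second is the Markov property. This proves (b).\qed

\section{Linear stability}\label{sec:stab}

From now on we are in the setting of Theorem~\ref{th:strong}. We work with functions on $\R\times\T$ of zero spatial mean, and we denote the space-time Fourier transform by $\tilde V(k,\tau)$. Functions of $(k,\tau)$ act as Fourier multipliers, and $\|\cdot\|$ now denotes the norm of $L^2(\R\times\T)$. Put
\[
\mu=\tau+k^3,\qquad w=|k|^\be+|\mu|,\qquad a=|k|^{1/2}(\la+w)^{-1/2},\qquad\Gamma=\{|\mu|\le|k|^{5/2}\}.
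\]
With $\ve_0=1-2b_0$ and $\si=\min(10^{-4}\be,\ve_0/40)$, define
\[
\|\vp\|_-=\|w^{-\si}\vp\|,\qquad\|\vp\|_+=\|(w^\si1_\Gamma+w^{-\si}1_{\Gamma^c})\vp\| .
\]
Let $\Psi=\sum\Psi_ke^{ikx}$ be a stationary solution, for $t\in\R$, of \eqref{eq:main} without the nonlinear term. The Gaussian processes $\Psi_k=\overline{\Psi_{-k}}$, $k\ge1$, are independent, and
\begin{equation}\label{eq:cov}
\E\big[\Psi_k(t)\overline{\Psi_k(t-s)}\big]=(2\pi)^{-1}e^{-s(|k|^\be+ik^3)},\qquad s\ge0.
\end{equation}
Fix $\eta\in C_c^\infty(\R)$ equal to $1$ on $[0,T]$, and put $h=\eta\,\Pi_N\Psi$.

\begin{proposition}\label{pro:stab}
Let $C_0,\ve>0$. There is $\la\ge1$, independent of $N$, with the following property. Let $r$ be any random function with $\E\||k|^{-1/2}w^{1/2}r\|_-\le C_0$. Then, with probability at least $1-\ve$, every $V=\Pi_NV$ of class $H^1$ in time which satisfies
\[
(\p_t+\la+D^\be+D^2\p_x)V=\Pi_N\p_x\big((2h+r)V\big)+f
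\]
obeys $\|a^{-1}V\|_-\lesssim\||k|^{-1/2}w^{-1/2}f\|_+$.
\end{proposition}

The proof rests on two lemmas. The first is deterministic.

\begin{lemma}\label{le:r}
The operator $\vp\mapsto a(r\,a\vp)$ satisfies
\[
\|w^\si a(r\,a\vp)\|\lesssim\la^{-\si}\||k|^{-1/2}w^{1/2}r\|_-\|\vp\|_- .
\]
\end{lemma}

\begin{proof}
We have $a\le\la^{-\si}|k|^{1/2}w^{-1/2+\si}$. By duality, it suffices to bound the trilinear form on $L^2$ with multiplier
\[
\mathcal M=|k_1k_2k_3|^{1/2}(w_1w_2w_3)^{-1/2+2\si}
\]
on the set $\sum k_j=\sum\tau_j=0$. Assume $w_1\ge w_2\ge w_3$. All $|k_j|$ are at most $2w_2^{1/\be}$, and $\sum\mu_j=3k_1k_2k_3$. Hence $|k_1k_2k_3|\lesssim w_1\lesssim w_2^{3/\be}$, and so $\mathcal M\lesssim(w_2w_3)^{-1/3}$. We conclude by H\"older's inequality in $L^2\times L^4\times L^4$ and Bourgain's estimate $\|V\|_{L^4(\R\times\T)}\lesssim\|\lan{\mu}^{1/3}V\|$; see \cite{B,T}.
\end{proof}

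The operator $\cK\vp=a(2h\,a\vp)$ is not small in the same sense. We separate the interactions which pass between a very low and a high frequency. For dyadic $J\ge1$, let $\Delta_J$ be the projection onto $J\le|k|<2J$. Let $E_J$ be the projection onto $w\le J^{\be/60}$ if $J\ge8$, and $E_J=0$ otherwise. On the range of $E_J$,
\begin{equation}\label{eq:EJ}
|k|\le J^{1/60}\le J/4,\qquad|\tau|\le2J^{1/20}.
\end{equation}
Define
\[
\cK_\uparrow=\sum_J\Delta_J\cK E_J,\qquad\cK_\downarrow=\sum_JE_J\cK\Delta_J,\qquad\cK_0=\cK-\cK_\uparrow-\cK_\downarrow .
\]
Finally, let $G=(\p_t+\la+D^\be+D^2\p_x)^{-1}$ and $U=a^{-2}G\,\Pi_N\p_x$. The symbol of $U$ has modulus at most $\sqrt2$.

\begin{lemma}\label{le:h}
Uniformly in $N$,
\[
\E\big(\|\cK_0\|_{-\to+}+\|\cK_\uparrow\|_{-\to-}+\|\cK_\downarrow\|_{+\to+}+\|\cK_\downarrow U\cK_\uparrow\|_{-\to+}\big)\lesssim\la^{-1/4}.
\]
\end{lemma}

\begin{proof}
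Let $Q_{K,W}$ be the projection onto $K\le|k|<2K$, $W\le w<2W$, for dyadic $K,W\ge1$. It vanishes unless $K^\be<2W$. We consider the blocks $Q_{K,W}\cK Q_{K',W'}$, and write $K_{\max}$, $W_{\max}$, $W_{\min}$ for the maxima and the minimum of the corresponding pairs.

\begin{claim}\label{cl:block}
For every $\delta>0$, the expected $L^2$ operator norm of this block is at most $C_\delta(WW')^\delta\min(B_1,B_2)$, where
\[
B_1=\frac{(KK'K_{\max})^{1/2}}{(\la+W)^{1/2}(\la+W')^{1/2}},\qquad B_2=(\la+W_{\min})^{-1/2}.
\]
\end{claim}

\begin{proof}
By the H\"older and Hausdorff-Young inequalities, for $2\le p<\infty$,
\begin{equation}\label{eq:HY}
\|Q_{K,W}\,a\,g\,a\,Q_{K',W'}\|\lesssim\frac{(KK')^{1/2}(K'W')^{1/p}}{(\la+W)^{1/2}(\la+W')^{1/2}}\|g\|_{L^p(\R\times\T)},
\end{equation}
where $g$ acts by multiplication. Only the pieces $h_J=\Delta_Jh$ with $J\le4K_{\max}$ contribute to the block, and $\E\|h_J\|_{L^p}\lesssim_pJ^{1/2}$. Taking $p$ large gives $B_1$.

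Put $\varrho=KK'J$. If $W_{\max}>\varrho/2$, the same computation bounds the contribution of $h_J$ by $B_2$. Otherwise the input and the output have $|\mu|\le\varrho$. The resonance function has size at least $3\varrho$, so only the part of $h_J$ with $|\mu|>\varrho$ contributes. We may then replace $h_J$ by
\[
g(t)=\int\varrho\,\vartheta(\varrho s)\big(h_J(t)-e^{-sD^2\p_x}h_J(t-s)\big)ds,
\]
where $\vartheta$ is a Schwartz function with $\int\vartheta=1$ and Fourier support in $[-1,1]$. By \eqref{eq:cov}, the difference in parentheses is Gaussian with variance $O(J^{1+\be}|s|)$. It is supported in a set of times of bounded measure. Hence $\E\|g\|_{L^p}\lesssim_p(J^{1+\be}/\varrho)^{1/2}$. Since $J^\be\lesssim W_{\max}$, \eqref{eq:HY} again gives $B_2$. The sum over $J$ costs a logarithm.
\end{proof}

We take $\delta<\si$. The blocks of $\cK_0$, $\cK_\uparrow$, $\cK_\downarrow$ are obtained from those of $\cK$ by composing with further projections, so the claim applies to them. For fixed $W,W'$, the number of pairs $K,K'$ is $O(\log(2W)\log(2W'))$.

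A nonzero block of $\cK_0$ has $W_{\min}\gtrsim K_{\max}^{\be/60}$. If $W_{\max}\ge K_{\max}^6$, then $B_1\le\la^{-1/2}W_{\max}^{-1/4}$. If not, then $B_2\lesssim\la^{-1/4}W_{\max}^{-\be/1440}$. In both cases the bound remains summable after multiplication by $(WW')^{\si+\delta}$.

A nonzero block of $\cK_\uparrow$ has $W'\lesssim W$. Its bound for the norm $-\to-$ is
\[
\la^{-1/4}W^{-\si+\delta}W'^{\,\si+\delta-1/4},
\]
which is summable. The same computation with $W$ and $W'$ exchanged treats $\cK_\downarrow1_\Gamma$. For $\cK_\downarrow1_{\Gamma^c}$ we have $W'\gtrsim K'^{5/2}$, $K\le K'^{1/60}$ and $W\lesssim W'$. Thus $B_1\lesssim\la^{-1/2}W'^{-1/20}$, which absorbs $(WW')^{\si+\delta}$.

It remains to treat the composition
\[
\cK_\downarrow U\cK_\uparrow=4\sum_JE_J\,a\,h\,(\Delta_JG\,\Pi_N\p_x)\,h\,a\,E_J .
\]
Fix $J\ge8$ and $|k|,|k'|\le J^{1/60}$. The $k$th Fourier coefficient of $\Pi_N\Psi\cdot\Delta_JG\,\Pi_N\p_x(\Pi_N\Psi\,e^{i(k'x+\tau't)})$ is $e^{i\tau't}\Theta_{k,k',\tau'}(t)$, where
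\[
\Theta=\sum_j\Psi_{k-j}(t)I_j(t),\qquad I_j(t)=ij\int_0^\infty e^{-s(\la+i\tau'+|j|^\be+ij^3)}\Psi_{j-k'}(t-s)\,ds .
\]
The sum runs over $J\le|j|<2J$ with $|j|,|j-k|,|j-k'|\le N$.

\begin{claim}\label{cl:theta}
$\E|\Theta_{k,k',\tau'}(t)|^2\lesssim J^{-1}\lan{\tau'}^4$.
\end{claim}

\begin{proof}
Put $d_j=\la+|j|^\be+|j-k'|^\be+i(\tau'+j^3-(j-k')^3)$. Since $k'\ne0$, we have $|j^3-(j-k')^3|\ge J^2$. Together with $|d_j|\ge1$ this gives $|d_j|^{-1}\lesssim J^{-2}\lan{\tau'}$. By \eqref{eq:cov},
\[
\E|I_j|^2=\frac{j^2\,\Re d_j}{2\pi(\la+|j|^\be)|d_j|^2}\lesssim\frac{\lan{\tau'}^2}{J^2},\qquad\E[\Psi_{k-j}I_j]=1_{k=k'}\frac{ij}{2\pi d_j}.
\]
Each summand of $\Theta$ is independent of all but boundedly many others. Hence the variance of $\Theta$ is $O(J^{-1}\lan{\tau'}^2)$.

For the mean we pair $j$ with $-j$, as is done for the KPZ equation in \cite{H}. We have $|d_j-d_{-j}|\lesssim Jk'^2$, so each pair contributes $O(J^{-2}k'^2\lan{\tau'}^2)$. At most $O(|k'|)$ indices are unpaired, and each contributes $O(J^{-1}\lan{\tau'})$. Thus $|\E\Theta|\lesssim J^{-1}k'^2\lan{\tau'}^2$, which suffices.
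\end{proof}

Let $\psi=E_J\psi$, and expand $\eta\psi$ in the exponentials $e^{i(k'x+\tau't)}$. The Cauchy-Schwarz inequality gives
\[
\|E_Jh(\Delta_JG\,\Pi_N\p_x)h\psi\|\lesssim\Big(\sum_{k,k'}\int\lan{\tau'}^{-6}\|\eta\Theta_{k,k',\tau'}\|_{L^2_t}^2d\tau'\Big)^{1/2}\|\lan{\p_t}^3(\eta\psi)\| .
\]
The first factor has expectation $O(J^{1/60-1/2})$. By \eqref{eq:EJ}, the second is $O(J^{3/20}\|\psi\|)$. The two factors $a$ contribute $\la^{-1}J^{1/60}$, and the weights in the norms contribute at most $J^\si$. The $J$th term is therefore $O(\la^{-1}J^{-1/4})$ in expectation, and we can sum over $J$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:stab}]
Let $\cK_1\vp=\cK_0\vp+a(r\,a\vp)$. By the two lemmas and Markov's inequality, we can choose $\la$ so that, with probability at least $1-\ve$, the four norms
\[
\|\cK_1\|_{-\to+},\qquad\|\cK_\uparrow\|_{-\to-},\qquad\|\cK_\downarrow\|_{+\to+},\qquad\|\cK_\downarrow U\cK_\uparrow\|_{-\to+}
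\]
are at most $\frac1{10}$. The function $\vp=a^{-1}V$ has $\|\vp\|_+<\infty$, and it solves
\[
\vp=U(\cK_1+\cK_\uparrow+\cK_\downarrow)\vp+\vp_0,\qquad\vp_0=a^{-1}Gf .
\]
We make a paracontrolled ansatz \cite{GIP}, in the operator form used in \cite{GKO}: put $\vp^\sharp=\vp-U\cK_\uparrow\vp$. Then $\|\vp^\sharp\|_+<\infty$ by the equation, $\|\vp\|_-\le2\|\vp^\sharp\|_+$, and
\[
\vp^\sharp=U\big(\cK_1\vp+\cK_\downarrow\vp^\sharp+\cK_\downarrow U\cK_\uparrow\vp\big)+\vp_0 .
\]
Hence $\|\vp^\sharp\|_+\le\frac{\sqrt2}2\|\vp^\sharp\|_++\|\vp_0\|_+$. Since $|\tilde\vp_0|\lesssim|k|^{-1/2}w^{-1/2}|\tilde f|$, the proposition follows.
\end{proof}

\section{Proof of Theorem~\ref{th:strong}}\label{sec:th2}

We compare two Galerkin solutions with the same data and noise, as Gubinelli and Jara \cite{GJ} did for $\be>\frac52$. The next lemma supplies the input for Proposition~\ref{pro:stab}.

\begin{lemma}\label{le:force}
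Let $N\le N'$ and $\la\ge0$. Put
\begin{align*}
g^N&=1_{[0,T]}\,\Pi_N\p_x(\Pi_Nu^N)^2,\\
f&=1_{[0,T]}\,e^{-\la t}\,\Pi_N\p_x\big[(\Pi_{N'}u^{N'})^2-(\Pi_Nu^{N'})^2\big].
\end{align*}
Then $\E\||k|^{-1/2}w^{-1/2}g^N\|_-^2\lesssim1$. Also $\E\||k|^{-1/2}w^{-1/2}f\|_+^2\to0$ as $N\to\infty$, uniformly in $N'$ and $\la$.
\end{lemma}

\begin{proof}
We apply Proposition~\ref{pro:avg} with parameter $\la_*$, and with $\chi=1$ or $\chi=e^{-\la t}$. For $l+m=k$ we have $\tau+l^3+m^3=\mu-3klm$. Hence both $\E|\tilde g^N(k,\tau)|^2$ and $\E|\tilde f(k,\tau)|^2$ are bounded by a constant times
\[
k^2\sum_{l+m=k}H_{k,l}(\mu),\qquad H_{k,l}(\mu)=\frac{\kM^{\be\ve_0}}{(\kM^\be+|\mu-3klm|)^{1+\ve_0}} .
\]
For $f$, only the terms with $|k|\le N<\max(|l|,|m|)$ occur.

Note that $|klm|\sim\kM^2\km$ and $\int H_{k,l}\,d\mu\lesssim1$. If $|\mu|\le\frac32|klm|$, then $H_{k,l}\lesssim|klm|^{-1}\km^{-\ve_0}$. Otherwise $w\gtrsim|klm|$. Consequently
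\begin{equation}\label{eq:H}
|k|\int H_{k,l}\,w^{-1-2\si}d\mu\lesssim\frac{|k|^{-2\si\be}}{|lm|},
\end{equation}
and the right side is summable over $k$ and $l$. This proves the bound for $g^N$. The part of $f$ outside $\Gamma$ is controlled by a tail of the same series.

On $\Gamma$ we have $w\lesssim N^{5/2}$, so the stronger weight costs a factor $N^{10\si}$. If $\km\ge2N^{1/2}$, then $|\mu|\le\frac32|klm|$ throughout $\Gamma$. For these terms, \eqref{eq:H} restricted to $\Gamma$ improves by a factor $N^{-\ve_0/2}$.

The terms with $\km<2N^{1/2}$ are of two kinds. If $|k|<2N^{1/2}$, the sum of $|lm|^{-1}$ over $l$ is $O(N^{-1})$. If, say, $|m|<2N^{1/2}$, then $|l+m|\le N<|l|$ leaves at most $|m|$ values of $l$. Each kind therefore contributes $O(N^{-1/2})$. The total on $\Gamma$ is $O(N^{10\si-\ve_0/2})$, which tends to zero.
\end{proof}

Let $\Psi$ be the linear solution with initial value $u_0$ and noise $\xi$, extended to a stationary process on $\R$. Put
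\[
r^N=(\p_t+D^\be+D^2\p_x)^{-1}g^N,
\]
so that $u^N=\Psi+r^N$ on $[0,T]$. For $N\le N'$ let $r=\Pi_N(r^N+r^{N'})$. By Lemma~\ref{le:force}, it satisfies the hypothesis of Proposition~\ref{pro:stab} with $C_0$ independent of $N$ and $N'$. Given $\ve>0$, take $\la$ from that proposition and $f$ from Lemma~\ref{le:force}.

Let $V$ be the solution of the linear equation in Proposition~\ref{pro:stab} which vanishes for $t\le0$. This is a finite system of ordinary differential equations, and $2h+r$ is continuous and integrable in time. Hence $V$ decays exponentially and is of class $H^1$ in time. On $[0,T]$ we have $2h+r=\Pi_N(u^{N'}+u^N)$, and uniqueness for the linear system gives
\[
V=e^{-\la t}\,\Pi_N(u^{N'}-u^N)\quad\text{on }[0,T].
\]
Since $\ve$ is arbitrary, Proposition~\ref{pro:stab} and Lemma~\ref{le:force} show that each Fourier coefficient $u^N_k$ is Cauchy in probability in $L^2(0,T)$.

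Next we improve the topology. The maximum of the Gaussian variables $|u_k^N(t)|^2$ over a time grid of mesh $|k|^{-8/\theta}$ has expectation $O(\log(2+|k|))$. The oscillation between grid points is controlled by \eqref{eq:holder}. Therefore
\[
\E\sup_{t\le T}|u^N_k(t)|^2\lesssim\log(2+|k|).
\]
Together with \eqref{eq:holder}, this makes the laws of $u^N$ tight in $C([0,T];H^s)$ for every $s<-\frac12$. On a compact subset of that space, convergence of each coefficient in $L^2(0,T)$ implies convergence in norm. Hence $u^N$ converges in probability to an adapted process $u$.

By Proposition~\ref{pro:avg} and \eqref{eq:tail}, the time integral of each Fourier coefficient of
\[
\Pi_N\p_x(\Pi_Nu^N)^2-\p_x(\Pi_Mu^N)^2
\]
tends to zero in mean square as $M\to\infty$, uniformly in $N\ge M$. Letting $N\to\infty$ and then $M\to\infty$ in \eqref{eq:N} shows that $u$ solves \eqref{eq:main} in the stated sense.

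All the variables $u^N_t$ and $u_t$ have law $\nu_1$. By density of bounded continuous functions, $F(u^N_t)\to F(u_t)$ in mean square for every $F\in L^2(\nu_1)$. Thus the semigroups $P_t^N$ of \eqref{eq:N} converge strongly to the operators $P_tF(u_0)=\E[F(u_t)\,|\,u_0]$, and the Markov property passes to the limit. Finally, $S\ge1$ on functions of mean zero, while $-i\Om+A^N$ is antisymmetric. The energy identity for $P^N_t$ therefore gives $\|P^N_tF\|\le e^{-t}\|F\|$ in $L^2(\nu_1)$ for such $F$, and this bound passes to the limit as well.\qed

\appendix
\section{Two integrals}\label{app}

We prove the estimates used in Proposition~\ref{pro:bil}.

\begin{lemma}\label{le:int}
There are $\ve_0\in(0,1)$ and $\theta\in(0,\frac12)$ such that the following hold for all $k\ne0$, $\La\ge1$, $n\ge1$ and $1\le\ell\le\infty$.
\begin{enumerate}
\item[(a)] $\displaystyle k^2\int(\La+\kM^\be)^{-\ve_0}(\La+\kM^\be+\kM^\al\km)^{-1+\ve_0}\,dl\lesssim\La^{-2\theta}|k|^\be$.
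\item[(b)] If $\al+3\be>5$, then $\displaystyle k^2\int\min\Big(\frac{n^2}{\La+\kM^\al\km},\frac1{\kM^\be}\Big)dl\lesssim n\La^{-2\theta}|k|^\be$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry we may take $k>0$ and $|l|\le|k-l|$. Then $\kM\sim\max(k,|l|)$ and $\km=\min(k,|l|)$. With these substitutions the integrands are nonincreasing in $|l|$, so a sum over $l\ne0$ is bounded by the corresponding integral over $l>0$. We will use that, for $c>1$ and $0<e<1$,
\begin{equation}\label{eq:elem}
\int_0^\infty\max(k,l)^{-c}\min(k,l)^{-e}\,dl\lesssim k^{1-c-e}.
\end{equation}

Consider (a), first with $k\ge1$. The integrand is at most
\[
\La^{-2\theta}\kM^{-c}\km^{-1+\ve_0},\qquad c=\al(1-\ve_0)+\be(\ve_0-2\theta).
\]
Either $\al>1$, or $\al=1<\be$. Hence $c>1$ when $\theta\ll\ve_0\ll1$. By \eqref{eq:elem}, the left side of (a) is $O(\La^{-2\theta}k^{2+\ve_0-c})$. The exponent of $k$ is below $\be$ for small $\ve_0$, because $\al+\be>2$.

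Now let $k\le1$. If $\be>1$, the integral is at most a constant times $\int_0^\infty(\La+l^\be)^{-1}dl\lesssim\La^{1/\be-1}$, and $k^2\le k^\be$. If $\be\le1$, then $\al>1$, and we may assume $\al(1-\ve_0)>1$. The integral is then at most a constant times
\[
\La^{-\ve_0}\Big(1+\int_0^\infty(1+kl^\al)^{-1+\ve_0}dl\Big)\lesssim\La^{-\ve_0}k^{-1/\al},
\]
and $k^{2-1/\al}\le k^\be$.

In (b) we have $\be>1$, since $\al\le2$. For $k\ge1$, bound the minimum by the geometric mean, which is at most
\[
n\La^{-2\theta}\kM^{-c}\km^{-1/2+2\theta},\qquad c=\tfrac\be2+\al\big(\tfrac12-2\theta\big).
\]
For small $\theta$ we have $c>1$, and \eqref{eq:elem} gives $O(n\La^{-2\theta}k^{5/2+2\theta-c})$. This exponent of $k$ is below $\be$ for small $\theta$, because $\al+3\be>5$. For $k\le1$, we use
\[
\int_0^\infty\min(n^2\La^{-1},l^{-\be})\,dl\lesssim(n^2\La^{-1})^{1-1/\be}\le n\La^{1/\be-1}
\]
and $k^2\le k^\be$.
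\end{proof}

\end{document}
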